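# The Multipass Quantum Streaming Complexity of Approximating Matrix Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the space needed to approximate the rank of a matrix over a finite field $\mathbb F_q$ when a classical or quantum algorithm reads the rows in $p$ passes. For large $r$, telling rank at most $r$ from rank at least $R$ takes space $\Theta(\frac1p r^2\log q)$, for all $r<R\le q^{r/40}$ and $p\le r$. This gives a lower bound for approximation factors up to $\sqrt{n/\log n}$, up to a constant. The earlier bound of Sherstov and Storozhenko stops at $\sqrt2$.

Our lower bound holds for independent random rows, even exponentially many of them. It follows that learning an $n$-bit parity with $p$ passes and $S$ qubits requires $pS=\Omega(n^2)$ or $2^{\Omega(n)}$ samples. The previous quantum bound was $\Omega(n)$ qubits for one pass, and the previous classical bound lost a factor doubly exponential in $p$.

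Both results come from a polynomial method for quantum streaming. On rows drawn from a random subspace of codimension $k$, the acceptance probability of a small-space algorithm is extremely close to a low-degree polynomial in $q^k$.

## 1. Introduction

Linear algebra over a finite field appears to require quadratic memory, and two lines of work have made this precise. The first studies the communication complexity of matrix rank [18, 11]. It culminates in the theorem of Sherstov and Storozhenko [17] that distinguishing $\operatorname{rk}(A+B)=r$ from any larger rank takes $\Omega(r^2\log q)$ qubits of communication. The second began with Raz's proof [14] that learning parity requires quadratic memory or exponentially many samples.

Each has a limitation. The communication bounds tolerate many passes and quantum messages, but they say nothing about a stream of rows once the two ranks differ by a factor above 2. The learning bounds handle exponentially long streams, but they deteriorate quickly with more passes or with quantum memory. We prove one theorem that has neither limitation.

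### 1.1. Matrix rank problem

An algorithm receives the rows of $M\in\mathbb F_q^{n\times n}$ in order, makes $p$ passes, and keeps $S$ bits or qubits between rows. Section 2.3 defines the model.

**Theorem 1.1.** *There is an absolute constant $r_0$ such that the following holds for every prime power $q$ and all integers $r_0\le r<R\le n$ with $R\le q^{r/40}$. For $1\le p\le r$, the space complexity of distinguishing $\operatorname{rk}M\le r$ from $\operatorname{rk}M\ge R$ in $p$ passes, with error $1/3$, is*
$$\Theta\Big(\frac{r^2\log q}{p}\Big)$$
*for both randomized and quantum algorithms. The lower bound holds for all $p\ge1$.*

A hypothesis of the form $R\le q^{O(r)}$ is necessary. If $R\ge10q^r$, mark each vector of $\mathbb F_q^n$ independently with probability $2/R$. One bit recording whether some row is marked then solves the problem.

**Corollary 1.2.** *There is an absolute constant $C$ such that whenever $\alpha\ge1$ and $n/\alpha^2\ge C(1+\log_q n)$, every $p$-pass quantum algorithm that outputs a number in $[\frac1\alpha\operatorname{rk}M,\ \alpha\operatorname{rk}M]$ with probability $2/3$ uses $\Omega(n^2\log q/(\alpha^4p))$ qubits.*

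Sherstov and Storozhenko [17] proved a bound of $\Omega(\frac1p n^2\log q)$ for constant $\alpha<\sqrt2$. In that range their result also allows error exponentially close to $1/2$. For larger constants, Chen et al. [1] ruled out classical algorithms with space $n^{2-\varepsilon}$ and $o(\sqrt{\log n})$ passes, over fields of size $\omega(n)$.

### 1.2. Subspace sources and parity learning

Theorem 1.1 rests on an average-case result. Let $\mathcal D_j$ be the distribution obtained by choosing a uniformly random $j$-dimensional subspace of $\mathbb F_q^n$ and then drawing $T$ independent uniform vectors from it.

**Theorem 1.3.** *Let $1000\le r<R\le n$ and $T\le q^{r/40}$. If a $p$-pass quantum algorithm with space $S$ satisfies $pS\le10^{-5}r^2\log q$, then its acceptance probabilities on $\mathcal D_r$ and $\mathcal D_R$ differ by $O(q^{-r/700})$.*

The case of one classical pass over $\mathbb F_2$ is due to Garg, Kothari, and Raz [4].

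In *parity learning*, $x\in\mathbb F_q^n$ is uniformly random. The algorithm receives samples $(a,\langle a,x\rangle)$ with $a$ uniform and must output $x$.

**Corollary 1.4.** *Let $n\ge1000$. A $p$-pass quantum algorithm with space $S$, where $pS\le10^{-5}n^2\log q$, and with at most $q^{n/40}-1$ samples learns parity with probability $O(q^{-n/700})$.*

The table compares the known results over $\mathbb F_2$. In each row, a learner needs either the stated memory or the stated number of samples. Here $c_p=O(100^{3^p})$.

| Source | Passes | Memory | Samples |
|---|---|---|---|
| Raz [14] | 1 | $\Omega(n^2)$ bits | $2^{\Omega(n)}$ |
| Garg, Raz, Tal [6] | 2 | $\Omega(n^{3/2})$ bits | $2^{\Omega(\sqrt n)}$ |
| Lyu, Tal, Wu, Yang [13] | $p$ | $n^2/c_p$ bits | $2^{n/c_p}$ |
| Liu, Raz, Zhan [12] | 1 | $\Omega(n^2)$ bits or $\Omega(n)$ qubits | $2^{\Omega(n)}$ |
| Corollary 1.4 | $p$ | $\Omega(n^2/p)$ qubits | $2^{\Omega(n)}$ |

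Corollary 1.4 answers the question of [12] on whether $O(n)$ qubits can suffice, and it does so for $p=o(n)$ passes. Quantum memory does give exponential savings on other streaming problems [7]. We note that [6, 12, 13] also cover learning problems without linear structure, which we do not treat.

### 1.3. Polynomial approximation

The preceding lower bounds follow from our main technical result. For a streaming algorithm, let $\operatorname{acc}(k)$ be its acceptance probability on $\mathcal D_{n-k}$.

**Theorem 1.5.** *Let $d\ge1$ be an integer, $n\ge1000d$, and $T\le q^{n/40}$. For every $p$-pass quantum algorithm with space $S$, there is a real polynomial $\pi$ of degree at most $9d$ such that*
$$|\operatorname{acc}(k)-\pi(q^k)|\le12\cdot2^{3pS}\,q^{-nd/8},\qquad k=0,1,\dots,12d.$$

The degree needed is thus proportional to the number of rows that fit in $pS$ qubits, however long the stream is in the allowed range. Theorem 1.5 is a streaming counterpart of Razborov's polynomial method for quantum communication [16], and of its version for polynomials in $q^k$ in [17]. Such polynomials appeared earlier in quantum query complexity [9].

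### 1.4. Previous approaches

The reduction in [17] divides the rows between two parties. The ranks of the two parts can be exchanged with $O(\log n)$ bits, and their sum determines $\operatorname{rk}M$ up to a factor of 2. No such reduction can therefore pass $\alpha=\sqrt2$. On a long random stream, moreover, each party can compute the hidden subspace alone. The memory bound must then be used at many points of the stream.

The proofs in [15, 5, 6, 13] do use it at every point. They condition on the memory state and truncate the resulting posterior distribution of the secret. Liu, Raz, and Zhan [12] explain why this truncation breaks down with large quantum memory. For several passes, [13] uses an induction on $p$, which causes the doubly exponential loss.

### 1.5. Our approach

*Trading passes for precision.* Cutting an algorithm between its passes writes it as a sum of $2^{O(pS)}$ single-pass computations. It therefore suffices to approximate single-pass computations by polynomials with error much smaller than $2^{-pS}$. Most of the work goes into reaching this precision.

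*Working backward.* We never condition on the memory. The rows come from $W^\perp$ for a hidden subspace $W$, and we follow the final observable backward in time. We average it over $W$, conditioned on two kinds of information: a tuple $A$ of rows known to lie in $W^\perp$, and a subspace $U$ known to lie in $W$. The latter is a "zoom-in" in the sense of Khot, Minzer, and Safra [8]. A weighted maximum of the norms of these averages is a scalar function $g_t(A)$. Reading a row corresponds to appending it to $A$.

*Discarding a row.* The key lemma keeps $A$ short. For all but a $q^{-\Omega(nm)}$ fraction of $m$-tuples $A$, some shorter tuple of linear combinations of $A$ has essentially as large a value of $g_t$. This is the only step that uses the memory bound. To prove it, we expand a resolvent along chains of subspaces of $\mathbb F_q^m$, and each new dimension in a chain contributes an exponentially small factor.

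What remains is a classical random walk on short tuples. We analyze it with the intersection-dimension argument from Raz's original paper [14].

## 2. Preliminaries

### 2.1. Linear algebra over finite fields

Write $\mathbb F=\mathbb F_q$ and $\langle y,a\rangle=\sum y_ia_i$. Logarithms are binary unless a base is shown. We use the standard estimate
$$\prod_{i\ge1}(1-q^{-i})\ge\tfrac14. \tag{2.1}$$
A uniformly random $k$-dimensional subspace of $\mathbb F^n$ contains a fixed $j$-dimensional subspace with probability
$$\prod_{i=0}^{j-1}\frac{q^k-q^i}{q^n-q^i}\le q^{(k-n)j}. \tag{2.2}$$
The left-hand side is a polynomial in $q^k$ of degree $j$.

Fix a nontrivial additive character $\chi$ of $\mathbb F$. For subspaces $U\subseteq W$ and $a\in U^\perp$,
$$\sum_{y\in W/U}\chi(\langle y,a\rangle)=|W/U|\cdot\mathbf 1[a\in W^\perp]. \tag{2.3}$$
The functions $a\mapsto\chi(\langle y,a\rangle)$, for $y\in\mathbb F^n/U$, are orthonormal under the uniform distribution on $U^\perp$.

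We view a tuple $A=(a_1,\dots,a_j)$ of vectors in $\mathbb F^n$ as an $n\times j$ matrix and write $|A|=j$. Its orthogonal complement is $A^\perp$. Fix a basis $c_1,\dots,c_i$ for each subspace $C\subseteq\mathbb F^j$, and put $A_C=(Ac_1,\dots,Ac_i)$.

### 2.2. Matrix norms

The spectral, trace, and Frobenius norms of a complex matrix are $\|X\|$, $\|X\|_\Sigma$, and $\|X\|_{\mathrm F}$. With $\langle X,Y\rangle=\operatorname{tr}(X^*Y)$, we have
$$|\langle X,Y\rangle|\le\|X\|\,\|Y\|_\Sigma,\qquad\|XY\|_{\mathrm F}\le\|X\|\,\|Y\|_{\mathrm F},\qquad\|X\|\le\|X\|_{\mathrm F}.$$

A *channel* is a completely positive, trace-preserving linear map. Its adjoint is positive and fixes the identity. The adjoint therefore maps Hermitian matrices to Hermitian matrices without increasing their spectral norm.

### 2.3. Streaming algorithms

A $p$-pass quantum algorithm with space $S$ has an $S$-qubit memory. On reading $a\in\mathbb F^n$ at position $t$ of pass $i$, it applies an arbitrary channel $\Phi_{i,t}^a$ to the memory. All passes see the same rows in the same order. The output is produced by a final measurement.

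Every part of the algorithm may depend on a random string, which does not count toward the space. Classical algorithms, and algorithms that read one entry at a time, are special cases.

## 3. Single-pass computations

This section proves the estimate behind Theorem 1.5. Section 3.1 defines the functions $g_t$, and Section 3.2 gives their Fourier analysis. Section 3.3 proves the discarding lemma, and Section 3.4 applies it to a random walk.

**Theorem 3.1.** *Let $d\ge1$ be an integer, $n\ge1000d$, and $1\le T\le q^{n/40}$. Let $\Theta_t^a$, for $1\le t\le T$ and $a\in\mathbb F^n$, be channels on $K\times K$ matrices. Let $H$ be Hermitian with $\|H\|\le1$. For each subspace $W\subseteq\mathbb F^n$, define*
$$f_T(W)=H,\qquad f_{t-1}(W)=\mathop{\mathbf E}_{a\in W^\perp}(\Theta_t^a)^*\big(f_t(W)\big).$$
*Suppose that $\psi\colon\{0,\dots,12d\}\to\mathbb R$ satisfies $\sum_k|\psi(k)|\le1$, and that $\sum_k\psi(k)\pi(q^k)=0$ for every polynomial $\pi$ of degree at most $9d$. Then*
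$$\Big\|\sum_{k=0}^{12d}\psi(k)\mathop{\mathbf E}_{\dim W=k}f_0(W)\Big\|\le6\sqrt K\,q^{-nd/8}.$$

Each $f_t(W)$ is Hermitian of norm at most 1. Throughout the section we use the parameters
$$m=8d,\quad\lambda=q^{3n/4},\quad\sigma=q^{m-n/4},\quad\theta=q^{-nd/8},\quad\Gamma=q^{96d^2},\quad\varepsilon=1/T.$$

### 3.1. Conditioned observables

Let $\nu$ be the signed measure that spreads mass $\psi(k)$ evenly over the $k$-dimensional subspaces, for $k\le12d$. By (2.2) and the hypothesis on $\psi$,
$$\sum_{W\supseteq U}\nu(W)=0\qquad\text{whenever }\dim U\le9d. \tag{3.1}$$

For a subspace $U$ and a tuple $A$ with $|A|\le m$, define
$$h_t(U,A)=\sum_{W:\ U\subseteq W\subseteq A^\perp}\nu(W)\,|W/U|^{|A|}f_t(W),$$
$$g_t(A)=\max\Big\{\theta,\ \max_U\lambda^{\dim U}\|h_t(U,A)\|\Big\}.$$
The matrix $h_t(U,A)$ is Hermitian, and it vanishes unless all vectors of $A$ lie in $U^\perp$. The norm in Theorem 3.1 is $\|h_0(0,\varnothing)\|$, which is at most $g_0(\varnothing)$.

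For a tuple $y$ of elements of $\mathbb F^n/U$, let $U+y$ be the preimage in $\mathbb F^n$ of its span. Put $z_t(U')=\sum_{W\supseteq U'}\nu(W)f_t(W)$. Applying (2.3) to each vector of $A=(a_1,\dots,a_j)\in(U^\perp)^j$ gives
$$h_t(U,A)=\sum_{y\in(\mathbb F^n/U)^j}\chi\Big(\sum_i\langle y_i,a_i\rangle\Big)\,z_t(U+y). \tag{3.2}$$

**Lemma 3.2.** *Let $|A|\le m$. Then:*

1. *$g_t(A)\le\Gamma$, and $\lambda^{\dim U}\|h_t(U,A)\|\le\theta$ whenever $\dim U>d$;*
2. *$g_T(A)=\theta$;*
3. *if $|A|<m$ and $t\ge1$, there is a subspace $U$ with $\dim U\le d$ and $g_{t-1}(A)\le\mathbf E_{a\in U^\perp}\,g_t(A,a)$.*

*Proof.* (1) On the support of $\nu$ we have $|W/U|^{|A|}\le q^{12dm}=\Gamma$. By (2.2),
$$\lambda^{\dim U}\|h_t(U,A)\|\le\Gamma\,q^{-(n/4-12d)\dim U}\le\Gamma.$$
For $\dim U>d$, the middle expression is at most $q^{108d^2-nd/4}\le\theta$.

(2) By (1), we need only consider $\dim U\le d$. Every subspace $U+y$ in (3.2) then has dimension at most $9d$. Since $f_T$ is constant, (3.1) gives $z_T(U+y)=0$.

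(3) For $W\supseteq U$, the subspace $W^\perp$ has index $|W/U|$ in $U^\perp$. Hence
$$f_{t-1}(W)=\mathop{\mathbf E}_{a\in U^\perp}|W/U|\,\mathbf 1[a\in W^\perp]\,(\Theta_t^a)^*\big(f_t(W)\big).$$
Summing over $W$ yields
$$h_{t-1}(U,A)=\mathop{\mathbf E}_{a\in U^\perp}(\Theta_t^a)^*\big(h_t(U,(A,a))\big).$$
Therefore $\lambda^{\dim U}\|h_{t-1}(U,A)\|\le\mathbf E_{a\in U^\perp}g_t(A,a)$ for every $U$. If $g_{t-1}(A)>\theta$, take a subspace $U$ attaining the maximum, which has dimension at most $d$ by (1). Otherwise take $U=0$. ∎

### 3.2. Fourier increments

Fix $t$ and $U$, and let $A$ be uniform in $(U^\perp)^m$. Write $Q=\mathbb F^n/U$. For a subspace $C\subseteq\mathbb F^m$, abbreviate
$$h=h_t(U,A),\qquad h_C=h_t(U,A_C),\qquad\gamma_C=\lambda^{-\dim U}g_t(A_C).$$
Then $\gamma_C>0$ and $\|h_C\|\le\gamma_C$. Both $h_C$ and $\gamma_C$ are functions of $A_C$.

Identify $Q^m$ with $Q\otimes\mathbb F^m$, and put $\chi_Y(A)=\chi(\sum_i\langle y_i,a_i\rangle)$ for $Y=(y_1,\dots,y_m)$. In particular, $\chi_{y\otimes c}(A)=\chi(\langle y,Ac\rangle)$. Let $\operatorname{row}(Y)$ be the smallest subspace $C$ with $Y\in Q\otimes C$.

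If $Y=\sum_sy'_s\otimes c_s$ with the $c_s$ linearly independent, then the $y'_s$ have the same span as the $y_i$. So (3.2) gives
$$h_C=\sum_{Y\in Q\otimes C}\chi_Y(A)\,z_t(U+Y).$$
For subspaces $C\subseteq C'$, define
$$v_{C,C'}=\sum_{Y:\ \operatorname{row}(Y)+C=C'}\chi_Y(A)\,z_t(U+Y).$$
This is a function of $A_{C'}$. For every $C$,
$$v_{C,C}=h_C,\qquad\sum_{C'\supseteq C}v_{C,C'}=h. \tag{3.3}$$

**Lemma 3.3.** *Let $C\subsetneq C'$ and $j=\dim C'-\dim C$. For any $K\times K$ matrix $X$ determined by $A_C$,*
$$\mathbf E\big[\|v_{C,C'}X\|_{\mathrm F}^2\ \big|\ A_C\big]\le\sigma^{2j}\gamma_C^2\,\|X\|_{\mathrm F}^2.$$

*Proof.* Extend a basis of $C$ to a basis of $C'$ by vectors $e_1,\dots,e_j$. Conditioned on $A_C$, the vectors $Ae_1,\dots,Ae_j$ are independent and uniform in $U^\perp$.

The tensors in the sum defining $v_{C,C'}$ are exactly those of the form $Y'+\sum_sy_s\otimes e_s$, where $Y'\in Q\otimes C$ and $y=(y_1,\dots,y_j)$ is linearly independent in $Q$. Thus
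$$v_{C,C'}=\sum_{y\text{ independent}}\chi\Big(\sum_s\langle y_s,Ae_s\rangle\Big)\,b(y),$$
where, by (2.3),
$$b(y)=\sum_{W\supseteq U+y}\nu(W)f_t(W)\sum_{Y'\in(W/U)\otimes C}\chi_{Y'}(A)=q^{j\dim C}\,h_t(U+y,A_C).$$
Since $U+y$ has dimension $\dim U+j$, the definition of $g_t$ gives $\|b(y)\|\le q^{jm}\lambda^{-j}\gamma_C$.

By orthonormality of the characters, the conditional expectation in the lemma equals $\sum_y\|b(y)X\|_{\mathrm F}^2$. There are at most $q^{nj}$ terms, and $q^{n/2}q^m/\lambda=\sigma$. ∎

### 3.3. Discarding a row

We keep the notation of Section 3.2. A *chain* is a sequence of subspaces $0=C_0\subsetneq C_1\subsetneq\dots\subsetneq C_\ell=\mathbb F^m$. A chain can be specified by an ordered basis of $\mathbb F^m$ and a set of dimensions, so there are at most $2^mq^{m^2}$ chains.

**Lemma 3.4.** *Suppose that $\xi$ is an eigenvalue of $h$ but not of any $h_C$ with $C\ne\mathbb F^m$. Put $G_C=(\xi I-h_C)^{-1}$. Then the matrix*
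$$Z=\sum_{\text{chains}}\big(v_{C_{\ell-1},C_\ell}G_{C_{\ell-1}}\big)\cdots\big(v_{C_1,C_2}G_{C_1}\big)\big(v_{C_0,C_1}G_{C_0}\big)$$
*satisfies $\|Z\|\ge1$.*

*Proof.* Define $Z_0=I$ and, for $C'\ne0$,
$$Z_{C'}=\sum_{C\subsetneq C'}v_{C,C'}G_CZ_C.$$
Then $Z=Z_{\mathbb F^m}$. By (3.3), we have $\xi I-h=(\xi I-h_C)-\sum_{C'\supsetneq C}v_{C,C'}$ for each $C$. Consequently,
$$(\xi I-h)\sum_{C\ne\mathbb F^m}G_CZ_C=\sum_{C\ne\mathbb F^m}Z_C-\sum_{C'\ne0}Z_{C'}=I-Z.$$
The left-hand side is singular, so $Z$ has eigenvalue 1. ∎

Call a tuple $B\in(\mathbb F^n)^m$ *exceptional at time $t$* if
$$g_t(B)>(1+\varepsilon)\max_{C\subsetneq\mathbb F^m}g_t(B_C).$$

**Lemma 3.5 (Discarding lemma).** *For each $t$, the number of exceptional tuples is at most*
$$q^{nm+nd}\sqrt K\,\big(2Tq^{2m-n/4}\big)^m.$$

*Proof.* An exceptional tuple $B$ has $g_t(B)>\theta$. By Lemma 3.2(1), the maximum defining $g_t(B)$ is attained at some $U$ with $\dim U\le d$ and $B\in(U^\perp)^m$. There are at most $q^{nd}$ subspaces of dimension at most $d$. It therefore suffices to fix $U$ and show that, for uniform $A\in(U^\perp)^m$,
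$$\Pr\big[\|h\|>(1+\varepsilon)\gamma_C\text{ for all }C\ne\mathbb F^m\big]\le\sqrt K\,\big(2Tq^{2m-n/4}\big)^m. \tag{3.4}$$

For a chain $\mathbf C$ and nonnegative integers $\mathbf r=(r_0,\dots,r_{\ell-1})$, put
$$\Pi_{\mathbf C,\mathbf r}=P_{\ell-1}\cdots P_1P_0,\qquad P_s=\frac{v_{C_s,C_{s+1}}}{\gamma_{C_s}}\Big(\frac{h_{C_s}}{\gamma_{C_s}}\Big)^{r_s}.$$
The matrix $X=(h_{C_s}/\gamma_{C_s})^{r_s}P_{s-1}\cdots P_0$ is determined by $A_{C_s}$. Its Frobenius norm is at most that of $P_{s-1}\cdots P_0$. Applying Lemma 3.3 for each $s$, starting from $\|I\|_{\mathrm F}^2=K$, gives
$$\mathbf E\,\|\Pi_{\mathbf C,\mathbf r}\|_{\mathrm F}^2\le K\sigma^{2m}.$$

Define the nonnegative random variable
$$\Xi=\sum_{\mathbf C}\sum_{\mathbf r}(1+\varepsilon)^{-\sum_s(r_s+1)}\|\Pi_{\mathbf C,\mathbf r}\|_{\mathrm F}.$$
We have $\sum_{r\ge0}(1+\varepsilon)^{-(r+1)}=T$ and $\ell\le m$. Hence
$$\mathbf E\,\Xi\le2^mq^{m^2}\cdot T^m\cdot\sqrt K\sigma^m=\sqrt K\,\big(2Tq^{2m-n/4}\big)^m.$$

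Now suppose that the event in (3.4) occurs. Since $h$ is Hermitian, it has an eigenvalue $\xi$ with $|\xi|>(1+\varepsilon)\gamma_C$ for all $C\ne\mathbb F^m$. Because $\|h_C\|\le\gamma_C$, the Neumann series for $G_C$ converges, and
$$v_{C,C'}G_C=\sum_{r\ge0}\Big(\frac{\gamma_C}{\xi}\Big)^{r+1}\frac{v_{C,C'}}{\gamma_C}\Big(\frac{h_C}{\gamma_C}\Big)^r.$$
Substituting this into Lemma 3.4 gives $1\le\|Z\|\le\Xi$. Markov's inequality now proves (3.4). ∎

### 3.4. A random walk on tuples

Start from the empty tuple $A_0$. For $t=1,\dots,T$, let $U$ be the subspace given by Lemma 3.2(3) for $A_{t-1}$. Draw a uniform $a\in U^\perp$ and put $A'_t=(A_{t-1},a)$. Then proceed as follows.

- If $|A'_t|<m$, set $A_t=A'_t$.
- If $|A'_t|=m$ and $A'_t$ is not exceptional at time $t$, set $A_t=(A'_t)_C$ for a proper subspace $C$ with $g_t(A'_t)\le(1+\varepsilon)g_t(A_t)$.
- Otherwise, *fail* and stop.

In particular, $|A_t|<m$ for as long as the walk continues.

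**Lemma 3.6.** *For every $t$ and every $B\in(\mathbb F^n)^m$,*
$$\Pr[A'_t=B]\le\big(Tq^{2m+d-n}\big)^m.$$

*Proof.* Let $L$ be the span of $B$, and define
$$\phi(A)=\dim\{c\in\mathbb F^{|A|}:Ac\in L\}.$$
Then $\phi(\varnothing)=0$ and $\phi(B)=m$. Replacing $A$ by $A_C$ does not increase $\phi$.

Appending a vector $a$ increases $\phi$ by at most 1, and it does so only if $a\in L+\operatorname{span}A$. That set has at most $q^{2m}$ elements, whereas $a$ is uniform in a set of size at least $q^{n-d}$. So each step increases $\phi$ with conditional probability at most $q^{2m+d-n}$.

Reaching $B$ requires $m$ increases. A union bound over their times completes the proof. ∎

*Proof of Theorem 3.1.* By Lemmas 3.5 and 3.6, and since $m=8d$,
$$\Pr[\text{fail}]\le T\,q^{nd}\sqrt K\,\big(2T^2q^{33d-n/4}\big)^{8d}=\sqrt K\,2^{8d}\,T^{16d+1}q^{264d^2-nd}.$$
Using $T\le q^{n/40}$ and $d\le n/1000$, we obtain
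$$\Gamma\Pr[\text{fail}]\le\sqrt K\,q^{368d^2+17nd/40-nd}\le\sqrt K\,\theta.$$

Let $u_t$ be the expectation of $g_t(A_t)$, counted as 0 if the walk has failed by time $t$. Lemma 3.2(1) and (3), together with the rules of the walk, give
$$u_{t-1}\le(1+\varepsilon)u_t+\Gamma\Pr[\text{fail at time }t].$$
Lemma 3.2(2) gives $u_T\le\theta$. Therefore
$$g_0(\varnothing)=u_0\le(1+\varepsilon)^T\big(\theta+\Gamma\Pr[\text{fail}]\big)\le2e\sqrt K\,\theta\le6\sqrt K\,\theta.\qquad∎$$

## 4. Multipass computations

We first deduce Theorem 1.5. We then apply it to subspace sources and to parity learning.

### 4.1. Polynomial approximation

*Proof of Theorem 1.5.* By linear programming duality, it suffices to show that
$$\Big|\sum_k\psi(k)\operatorname{acc}(k)\Big|\le12\cdot2^{3pS}q^{-nd/8} \tag{4.1}$$
for every $\psi$ as in Theorem 3.1. By averaging, we may fix the algorithm's random string.

On input $a_1,\dots,a_T$, pass $i$ applies the channel $\Psi_i=\Phi_{i,T}^{a_T}\circ\dots\circ\Phi_{i,1}^{a_1}$. The algorithm accepts with probability $\langle E,\Psi_p\circ\dots\circ\Psi_1(\rho)\rangle$, where $\rho$ is the initial state and $0\preceq E\preceq I$.

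Between consecutive passes, expand the state in the orthonormal basis of $4^S$ matrix units. This writes the acceptance probability as a sum of $4^{S(p-1)}$ terms of the form
$$\prod_{i=1}^p\langle E_i,\Psi_i(\rho_i)\rangle=\big\langle E',\ \Theta_T^{a_T}\circ\dots\circ\Theta_1^{a_1}(\rho')\big\rangle.$$
Here $\rho_1=\rho$ and $E_p=E$, and $E_i=\rho_{i+1}$ is a matrix unit for $i<p$. On the right-hand side,
$$E'=\bigotimes_iE_i,\qquad\rho'=\bigotimes_i\rho_i,\qquad\Theta_t^a=\bigotimes_i\Phi_{i,t}^a.$$
The $\Theta_t^a$ are channels in dimension $K=2^{pS}$. Also $\|E'\|\le1$ and $\|\rho'\|_\Sigma\le1$.

Write $E'=H_1+\mathrm iH_2$ with $H_1,H_2$ Hermitian of norm at most 1. For either choice of $H$, the average of $\langle H,\Theta_T^{a_T}\circ\dots\circ\Theta_1^{a_1}(\rho')\rangle$ over independent rows from $W^\perp$ is $\langle f_0(W),\rho'\rangle$. If $W$ is uniform of dimension $k$, these rows have distribution $\mathcal D_{n-k}$.

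By Theorem 3.1, each term contributes at most $12\cdot2^{pS/2}q^{-nd/8}$ to the left-hand side of (4.1). Summing over the terms proves (4.1). ∎

### 4.2. Subspace sources

A bounded polynomial in $q^k$ changes very little between $k=0$ and $k=1$. The next lemma plays the role of the univariate dual objects in [17].

**Lemma 4.1.** *If $\deg\pi\le9d$ and $|\pi(q^k)|\le2$ for $k=0,\dots,12d$, then $|\pi(1)-\pi(q)|\le32q^{-3d}$.*

*Proof.* The polynomial $\tau(z)=(\pi(z)-\pi(q))/(z-q)$ has degree less than $9d$. At the nodes $z_i=q^{3d+i}$, for $i=1,\dots,9d$, it satisfies $|\tau(z_i)|\le8/z_i$. By (2.1), the Lagrange coefficients at the point 1 satisfy
$$\prod_{j\ne i}\Big|\frac{1-z_j}{z_i-z_j}\Big|\le\prod_{j>i}\frac1{1-q^{i-j}}\prod_{j<i}\frac1{q^{i-j}-1}\le4.$$
Hence $|\tau(1)|\le32\sum_i1/z_i\le32q^{-3d}/(q-1)$, as required. ∎

*Proof of Theorem 1.3.* Fix $N$ with $r<N\le R$. We compare $\mathcal D_N$ with $\mathcal D_{N-1}$.

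Use the random string to choose a uniform injective linear map $\mathbb F^N\to\mathbb F^n$, and apply it to each row before running the algorithm. The result is an algorithm for rows in $\mathbb F^N$ with the same passes and space. Its values $\operatorname{acc}(0)$ and $\operatorname{acc}(1)$ are the original acceptance probabilities on $\mathcal D_N$ and $\mathcal D_{N-1}$.

Apply Theorem 1.5 in dimension $N$ with $d=\lfloor N/1000\rfloor\ge N/2000$. The hypothesis on $pS$ gives $2^{3pS}\le q^{Nd/16}$. The approximation error is therefore at most $12q^{-Nd/16}\le q^{-3d}$. By Lemma 4.1,
$$|\operatorname{acc}(0)-\operatorname{acc}(1)|\le34q^{-3d}\le34q^{-N/700}.$$
Summing over $N=r+1,\dots,R$ proves the theorem. ∎

### 4.3. Parity learning

*Proof of Corollary 1.4.* Suppose that a learner succeeds with probability $\delta$. We build a distinguisher for rows $(a,b)\in\mathbb F^n\times\mathbb F$ that uses one extra row at the end of the stream. It runs the learner and ignores the extra row until the last pass. It then measures the learner's output $\hat x$ and accepts if the extra row satisfies $b=\langle a,\hat x\rangle$. This needs no additional memory.

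Under $\mathcal D_{n+1}$, the acceptance probability is $1/q$. Under $\mathcal D_n$, the rows come from a random hyperplane, and there are two cases.

- With probability at least $1/2$, the hyperplane is the graph of $a\mapsto\langle a,x\rangle$. Conditioned on this, $x$ is uniform, and the acceptance probability is $\delta+(1-\delta)/q$.
- Otherwise, $b$ is uniform and independent of $a$, and the acceptance probability is $1/q$.

The advantage is thus at least $\delta/4$. Theorem 1.3 with $r=n$ and $R=n+1$ completes the proof. ∎

## 5. The matrix rank problem

We now prove the two halves of Theorem 1.1.

### 5.1. Streaming lower bounds

Take a $p$-pass algorithm with space $S$ that accepts when $\operatorname{rk}M\ge R$ and rejects when $\operatorname{rk}M\le r$, with error $1/3$. A constant number of parallel copies reduces the error to $1/10$. Give the resulting algorithm $T=R$ rows from $\mathcal D_r$ or $\mathcal D_R$, followed by $n-R$ zero rows.

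Under $\mathcal D_r$ the rank is at most $r$, so the acceptance probability is at most $1/10$. Under $\mathcal D_R$ the rank is $R$ with probability at least $1/4$, by (2.1), so the acceptance probability is at least $9/40$. The advantage is at least $1/8$. For large enough $r_0$, Theorem 1.3 forces $pS=\Omega(r^2\log q)$. This is the lower bound in Theorem 1.1.

*Proof of Corollary 1.2.* Put $r=\lceil n/\alpha^2\rceil-1$ and $R=n$. Since $\alpha r<n/\alpha$, an $\alpha$-approximation separates rank at most $r$ from rank $n$. For large enough $C$, we have $r\ge r_0$ and $n\le q^{r/40}$, so the lower bound above applies. ∎

### 5.2. Streaming upper bounds

The matching algorithm combines the random projection of Clarkson and Woodruff [2] with the block Krylov method of Wiedemann [19] and Coppersmith [3]; see also Lanczos [10].

**Proposition 5.1.** *For $1\le p\le r<n$, a randomized algorithm with $p$ passes and space $O(\frac1pr^2\log q)$ decides whether $\operatorname{rk}M\le r$ with error at most $1/3$.*

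*Proof.* Put $N=r+1$, $s=\lceil p/2\rceil$, and $b=\lceil N/s\rceil=O(N/p)$. Use the random string to choose uniform matrices
$$P\in\mathbb F^{N\times n},\qquad Q\in\mathbb F^{n\times N},\qquad X,Y\in\mathbb F^{N\times b},$$
and let $B=PMQ$.

Given an $N\times b$ matrix $V$, one pass computes $BV$ by adding up the contributions of the rows of $M$. In $2s-1\le p$ passes, the algorithm computes and stores $Y^{\mathsf T}B^iX$ for $i=1,\dots,2s-1$. This takes $O(Nb+pb^2)=O(r^2/p)$ field elements.

The algorithm reports $\operatorname{rk}M>r$ if the following block matrix has rank $N$:
$$\big[Y^{\mathsf T}B^{i+j+1}X\big]_{0\le i,j<s}=\mathcal K(B^{\mathsf T},Y)^{\mathsf T}\,B\,\mathcal K(B,X),$$
where $\mathcal K(B,X)=[X,\ BX,\ \dots,\ B^{s-1}X]$. It never does so when $\operatorname{rk}M\le r$.

Suppose that $\operatorname{rk}M\ge N$. By (2.1), $MQ$ has rank $N$ with probability at least $1/4$, and in that case $B$ is uniform. So $B$ is nonsingular with probability at least $1/16$. Condition on this event, which makes $B$ uniform among nonsingular matrices.

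Reveal the first $N$ columns $x_1,\dots,x_N$ of $\mathcal K(B,X)$ in order, and suppose that $x_1,\dots,x_i$ are independent.

- If $i<b$, then $x_{i+1}$ is uniform.
- If $i\ge b$, then $x_{i+1}=Bx_{i+1-b}$ is uniform outside $\operatorname{span}(x_{b+1},\dots,x_i)$.

In both cases, $x_{i+1}$ lies in $\operatorname{span}(x_1,\dots,x_i)$ with probability at most $q^{i-N}$. By (2.1), $\mathcal K(B,X)$ has rank $N$ with probability at least $1/4$.

Let $\beta(B)=\Pr_X[\operatorname{rk}\mathcal K(B,X)=N]$. This depends only on the similarity class of $B$, and $B^{\mathsf T}$ is similar to $B$. Both Krylov matrices therefore have rank $N$ with probability $\mathbf E\,\beta(B)^2\ge1/16$.

Altogether, the algorithm reports $\operatorname{rk}M>r$ with probability at least $1/256$. A constant number of parallel repetitions reduces the error to $1/3$. ∎

This completes the proof of Theorem 1.1.
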